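\documentclass[11pt,a4paper]{amsart}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Tan}{Tan}
\newcommand{\cnt}{\mathscr{C}}
\newcommand{\density}{\boldsymbol{\Theta}}
\newcommand{\without}{\sim}
\newcommand{\simp}{\bigtriangleup}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\restrict}{\mathbin{\llcorner}}
\newcommand{\proj}[1]{#1_\natural}
\newcommand{\pproj}[1]{{#1}_\natural^\perp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\LM}{\mathcal{L}}
\newcommand{\kav}{\mathcal{K}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\oball}[2]{\mathbf{U}({#1},{#2})}
\newcommand{\cball}[2]{\mathbf{B}({#1},{#2})}

\swapnumbers
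\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\setlist[enumerate,1]{label=(\alph*), ref=(\alph*), leftmargin=*}

\title[Higher order rectifiability via Riesz transforms]{Higher order rectifiability of measures via hypersingular Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a Radon measure over $\R^n$ with growth of degree $m$ and let $0<\alpha<1$. We prove that if the truncated Riesz transforms of $\mu$ of homogeneity $-m-\alpha$ are bounded in $L^2(\mu)$, then the set where $\mu$ has positive upper density is countably $(\mu,m)$ rectifiable of class $\cnt^{1,\alpha}$. On the set of positive lower density it is enough that the first variation of the Riesz energy be square integrable. The codimension is arbitrary and there is a converse: these singular integrals and the quadratic discrete curvature energy of order $\alpha$ describe the same class of measures.
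\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In dimension one, rectifiability can be detected either by the Menger curvature or by the Cauchy transform, and Melnikov's identity relates the two; see~\cite{MMV96,Leg99}. In higher dimensions the identity has no counterpart~\cite{Far99} and the two approaches were developed separately. Discrete curvatures were tied to rectifiability by Lerman and Whitehouse~\cite{LW09,LW11} and by Meurer~\cite{Meu18}. The question of David and Semmes~\cite{DS93}, whether boundedness of the Riesz transform implies uniform rectifiability, was answered in codimension one by Nazarov, Tolsa, and Volberg~\cite{NTV14} and in the remaining codimensions in the recent preprint~\cite{OAI26}.

A set $A\subseteq\R^n$ is called \emph{countably $(\mu,m)$ rectifiable of class $\cnt^{1,\alpha}$} if countably many $m$ dimensional submanifolds of class $\cnt^{1,\alpha}$ cover $\mu$ almost all of it; see~\cite{AS94}. The curvature approach to this notion was initiated by Kolasi\'nski~\cite{Kol17}. Let $\simp(a,b_1,\ldots,b_{m+1})$ be the convex hull of the points listed. The quadratic member of his family of functionals is
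\[
\kav^\alpha_\mu(a)=\int_{\cball a1^{m+1}}\frac{\HM^{m+1}(\simp(a,b_1,\ldots,b_{m+1}))^2}{\diam(\{a,b_1,\ldots,b_{m+1}\})^{(m+1)(m+2)+2\alpha}}\ud\mu^{m+1}(b_1,\ldots,b_{m+1})\,.
\]
He proved rectifiability of class $\cnt^{1,\alpha}$ for measures such that
\begin{equation}
\label{eq:kol}
0<\density^m_*(\mu,a)\le\density^{*m}(\mu,a)<\infty\quad\text{and}\quad\kav^\alpha_\mu(a)<\infty\quad\text{for $\mu$ almost all $a$}\,.
\end{equation}
Related criteria were found by Ghinassi~\cite{Ghi20}, Ghinassi and Goering~\cite{GG20}, and Del Nin and Idu~\cite{DI22}. They involve the quantities
\[
\beta_\mu(a,r)=\inf_L\Bigl(r^{-m-2}\int_{\cball ar}\dist(y,L)^2\ud\mu(y)\Bigr)^{1/2}\,,\qquad
J^\alpha_\mu(a)=\int_0^1\frac{\beta_\mu(a,r)^2}{r^{2\alpha}}\frac{\ud r}r\,,
\]
where $L$ ranges over affine $m$ dimensional planes. All these conditions bound the deviation from flatness directly, as a bound on the full second fundamental form would. For integral varifolds much less is needed: by the theorem of Menne~\cite{Men13}, a bound on the first variation gives rectifiability of class~$\cnt^2$.

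In this article we show that a single singular integral detects rectifiability of class $\cnt^{1,\alpha}$ in every dimension and codimension, and that it matches the functional $\kav^\alpha_\mu$. Let $m\in(0,n)$ be a real number, $\alpha\in(0,1)$, and $s=m+\alpha$. We consider Radon measures $\mu$ over $\R^n$ such that for some $M\in[1,\infty)$
\begin{equation}
\label{eq:growth}
\mu(\cball xr)\le Mr^m\quad\text{for $x\in\R^n$ and $r>0$}\,,
\end{equation}
and we set
\[
K(x)=\frac{x}{|x|^{s+1}}\,,\qquad R_\varepsilon\mu(x)=\int_{\R^n\without\cball x\varepsilon}K(x-y)\ud\mu(y)\,.
\]
The kernel is more singular than the usual $m$ dimensional Riesz kernel, and \eqref{eq:growth} only gives $|R_\varepsilon\mu|\le C\varepsilon^{-\alpha}$. For an open set $U\subseteq\R^n$ we use two conditions. The first one is
\begin{equation}
\label{eq:R}
\sup_{\varepsilon>0}\int_S|R_\varepsilon\mu|^2\ud\mu<\infty\quad\text{for each compact $S\subseteq U$}\,.
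\end{equation}
The second one requires that there exist $H\in L^2_{\mathrm{loc}}(U,\mu;\R^n)$ such that
\begin{equation}
\label{eq:V}
\frac12\iint(X(x)-X(y))\bullet K(x-y)\ud\mu(x)\ud\mu(y)=\int X\bullet H\ud\mu
\end{equation}
for all Lipschitz vector fields $X$ with compact support in $U$. It follows from~\eqref{eq:R} by taking a weak limit of $R_\varepsilon\mu$. Up to sign, the left side of~\eqref{eq:V} is the first variation of the Riesz energy of order $s-1$. Thus $H$ is a nonlocal mean curvature of $\mu$, defined without any a priori regularity.

Our main result is the following.

\begin{thm}
\label{thm:main}
Suppose $\mu$ satisfies~\eqref{eq:growth} and either
\begin{enumerate}
\item\label{i:upper} condition \eqref{eq:R} holds and $A=\{a\in U:\density^{*m}(\mu,a)>0\}$, or
\item\label{i:lower} condition \eqref{eq:V} holds and $A=\{a\in U:\density^m_*(\mu,a)>0\}$.
\end{enumerate}
If $\mu(A)>0$, then $m$ is an integer, $A$ is countably $(\mu,m)$ rectifiable of class $\cnt^{1,\alpha}$, and
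\[
J^\alpha_\mu(a)<\infty\quad\text{and}\quad\kav^\alpha_\mu(a)<\infty\quad\text{for $\mu$ almost all $a\in A$}\,.
\]
Moreover, $\cnt^{1,\alpha}$ cannot be replaced by $\cnt^{1,\alpha'}$ for any $\alpha'>\alpha$.
\end{thm}

Part~\ref{i:upper} assumes no lower density bound. In particular it applies to almost all of $\Sigma\cap U$ when $\mu=\HM^m\restrict\Sigma$. Part~\ref{i:lower} is a nonlocal analogue of the rectifiability theorems of Allard~\cite{All72} and Menne~\cite{Men13}, with no integrality assumption on the density.

The conclusion is also sufficient, up to passing to a dominating measure. By a \emph{Sobolev graph} we mean an isometric image of the graph of a compactly supported function $f\in\cnt^{1,\alpha}\cap W^{1+\alpha,2}(\R^m,\R^{n-m})$.

\begin{thm}
\label{thm:char}
Suppose $m$ is an integer and $\mu$ is a Radon measure over $\R^n$. The following are equivalent.
\begin{enumerate}
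\item\label{i:riesz} $\mu\ll\sum_{i=1}^\infty\nu_i$, where each $\nu_i$ satisfies~\eqref{eq:growth} for some $M$, has positive upper density $\nu_i$ almost everywhere, and satisfies~\eqref{eq:R} with $U=\R^n$.
\item\label{i:menger} $\mu\ll\sum_{i=1}^\infty\nu_i$, where each $\nu_i$ is a Radon measure satisfying~\eqref{eq:kol}.
\item\label{i:graphs} $\mu\ll\HM^m$ and $\mu$ is carried by countably many Sobolev graphs.
\end{enumerate}
\end{thm}

The relation between curvature energies and fractional Sobolev graphs goes back to Blatt and Kolasi\'nski~\cite{BK12}; the point of~\ref{thm:char} is condition~\ref{i:riesz}. For bounded $H$ the same proof gives regularity almost everywhere.

\begin{thm}
\label{thm:reg}
Suppose $\mu$ satisfies~\eqref{eq:growth} and~\eqref{eq:V} with $H$ bounded, and $c>0$, and $\mu(\cball xr)\ge cr^m$ for $x\in U\cap\spt\mu$ and $0<r\le1$. Then $\mu$ almost every point of $U$ has a neighborhood in which $\spt\mu$ is an $m$ dimensional submanifold of class $\cnt^{1,\alpha}$.
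\end{thm}

The closest earlier results that we know are the following. Mattila and Preiss~\cite{MP95}, Vihtil\"a~\cite{Vih96}, and Tolsa~\cite{Tol08} obtained integrality of the dimension or rectifiability of class $\cnt^1$ from the Riesz transform whose homogeneity equals the dimension, that is, for $\alpha=0$. Riesz transforms of noninteger homogeneity $s$ have mostly been studied on measures with growth of degree~$s$, as in~\cite{JNRT20}; our measures have infinite $s$ dimensional density. Regularity of class $\cnt^{1,\alpha}$ was deduced from nonlocal conditions by Caffarelli, Roquejoffre, and Savin~\cite{CRS10} and by Mitrea, Mitrea, and Verdera~\cite{MMV16}, in both cases for boundaries of domains.

The proof of~\ref{thm:main} goes as follows. Section~\ref{sec:planes} reduces the conclusions to finiteness of $J^\alpha_\mu$. In section~\ref{sec:density} we show that under~\eqref{eq:R} a Gaussian density ratio is almost monotone, which reduces part~\ref{i:upper} to part~\ref{i:lower}. Tangent measures of $\mu$ satisfy~\eqref{eq:V} with $H=0$, and we study such measures in section~\ref{sec:stationary}. A maximum principle produces one scale at which $\mu$ is nearly flat, and a Liouville theorem shows that a flat limit has constant density. The central step is the improvement of flatness in~\ref{lem:decay}. It rests on the observation that \eqref{eq:V} is an exact \emph{linear} elliptic equation of order $1+\alpha$ for each coordinate function on the space $(\R^n,\mu)$. No Lipschitz approximation is needed and the codimension plays no role. We use the equation only modulo constants. Then the error at a given scale is an oscillation of $H$, and these oscillations are square summable by section~\ref{sec:osc}. This yields the exact exponent $\alpha$. Section~\ref{sec:converse} contains the converse and the sharpness.

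Several ingredients are adapted from elsewhere. The reduction of dimension by touching balls comes from~\cite{MP95,Vih96}, the positivity of the normal component of the Riesz transform was used in~\cite{Tol08}, and the Gaussian function in~\cite{KP02}. The energy identities for symmetric kernels are standard, see~\cite{CCV11}, and so is the combination of a blow-up with a Liouville theorem, see~\cite{Ser15}. We do not know whether~\ref{thm:main}\ref{i:lower} holds with the upper density, nor whether~\eqref{eq:growth} can be dropped.

\section{Notation}
\label{sec:notation}

We mostly follow~\cite{Fed69}. Open and closed balls are denoted by $\oball ar$ and $\cball ar$, the scalar product by $\bullet$, the difference of sets by $\without$, and Lebesgue measure by $\LM^m$. The densities $\density^m_*(\mu,a)$ and $\density^{*m}(\mu,a)$ are, up to a normalizing constant, the lower and upper limits of $r^{-m}\mu(\cball ar)$ as $r\downarrow0$. For a linear subspace $T$ we write $\proj T$ and $\pproj T$ for the orthogonal projections onto $T$ and $T^\perp$. Weak convergence of measures is tested on continuous functions with compact support. The numbers $n$, $m$, $\alpha$, and $s=m+\alpha$ are fixed as in the introduction. The letter $C$ denotes finite constants which may change from line to line.

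Summing over dyadic annuli one sees that~\eqref{eq:growth} implies, for $\eta>0$,
\begin{equation}
\label{eq:annuli}
\int_{\cball xr}|x-y|^{1-s}\ud\mu(y)\le Cr^{1-\alpha}\,,\qquad
\int_{\R^n\without\cball xr}|x-y|^{-m-\eta}\ud\mu(y)\le C_\eta r^{-\eta}\,.
\end{equation}
We set $k(x,y)=|x-y|^{-s-1}$ and
\[
\en_\mu(u,\varphi)=\frac12\iint(u(x)-u(y))(\varphi(x)-\varphi(y))k(x,y)\ud\mu(x)\ud\mu(y)\,,\qquad\en_\mu(\varphi)=\en_\mu(\varphi,\varphi)\,.
\]
By~\eqref{eq:annuli} the integral converges absolutely if $u$ and $\varphi$ are Lipschitz and $\varphi$ has compact support. Condition~\eqref{eq:V} says that
\begin{equation}
\label{eq:linear}
\en_\mu(u,\varphi)=\nabla u\bullet\int\varphi H\ud\mu
\end{equation}
for all affine $u:\R^n\to\R$ and all Lipschitz $\varphi$ with compact support in $U$. A measure is called \emph{stationary} if it satisfies~\eqref{eq:growth} for some $M$ and~\eqref{eq:linear} with $U=\R^n$ and $H=0$.

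We define $\mu_{a,r}(S)=r^{-m}\mu(a+rS)$. This rescaling preserves~\eqref{eq:growth} and replaces $H$ by the function $x\mapsto r^\alpha H(a+rx)$. If measures $\mu_l$ satisfy~\eqref{eq:growth} with one $M$ and converge weakly to $\nu$, then
\begin{equation}
\label{eq:limit}
\en_{\mu_l}(u,\varphi)\to\en_\nu(u,\varphi)
\end{equation}
for Lipschitz $u$ and compactly supported Lipschitz $\varphi$, since by~\eqref{eq:annuli} the regions where $|x-y|$ is very small or very large contribute uniformly little.

\section{Approximating planes and a criterion for graphs}
\label{sec:planes}

In this section $m$ is an integer and $\mu$ satisfies~\eqref{eq:growth}. The arguments are close to those of~\cite{Kol17,GG20,DI22}; we include them since we need the statements in a specific form. Note that $\beta_\mu\le C$ and that $\beta_\mu(a,r)\le2^{(m+2)/2}\beta_\mu(a,t)$ for $r\le t\le2r$. If $\mu(\cball ar)>0$, then a plane realizing $\beta_\mu(a,r)$ contains the center of mass of $\mu\restrict\cball ar$, so it meets $\cball ar$.

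\begin{rem}
\label{rem:spread}
For $0<\tau\le1$ the points of $\cball ar$ within distance $\tau r$ of an affine plane of dimension less than $m$ can be covered by $C\tau^{1-m}$ balls of radius $\tau r$. Hence they have measure at most $CM\tau r^m$.
\end{rem}

\begin{lem}
\label{lem:planes}
Suppose $c>0$, and $\mu(\cball ar)\ge cr^m$, and $L$, $L'$ are affine $m$ dimensional planes, and
\[
\delta^2=r^{-m-2}\int_{\cball ar}\dist(y,L)^2+\dist(y,L')^2\ud\mu(y)\,.
\]
Then $\dist(x,L')\le\dist(x,L)+C\delta(r+|x-a|)$ for $x\in\R^n$, where $C=C(n,M,c)$.
\end{lem}

\begin{proof}
Assume $a=0$ and $r=1$. By Chebyshev's inequality and~\ref{rem:spread} there are $y_0,\ldots,y_m\in\cball01$ within distance $C\delta$ of both planes, each at distance at least $\tau=\tau(n,M,c)$ from the affine span of the preceding ones. Then $\dist(x,L')\le1+|x|+C\delta$, so we may assume that $\delta$ is small. In that case the projections $z_i$ of $y_i$ onto $L$ satisfy $|(z_1-z_0)\wedge\cdots\wedge(z_m-z_0)|\ge\tau^m/2$. The projection $z$ of $x$ onto $L$ is therefore an affine combination of the $z_i$ with coefficients bounded by $C(1+|x|)$. Since $\dist(z_i,L')\le C\delta$, we get $\dist(z,L')\le C\delta(1+|x|)$.
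\end{proof}

Set $b(a,r)=\int_0^r\beta_\mu(a,t)t^{-1}\ud t$. The inequalities of Schwarz and Hardy give
\begin{equation}
\label{eq:hardy}
\sup_{0<r\le1}\frac{b(a,r)^2}{r^{2\alpha}}+\int_0^1\frac{b(a,r)^2}{r^{2\alpha}}\frac{\ud r}r\le CJ^\alpha_\mu(a)\,.
\end{equation}

\begin{lem}
\label{lem:curvature}
Suppose $c>0$ and $\mu(\cball ar)\ge cr^m$ for $0<r\le1$.
\begin{enumerate}
\item\label{i:tangent} If $b(a,1)<\infty$, then there is an affine $m$ dimensional plane $L_a$ through $a$ such that
\[
r^{-m-2}\int_{\cball ar}\dist(y,L_a)^2\ud\mu(y)\le Cb(a,4r)^2\quad\text{for $0<r\le1$}\,.
\]
\item\label{i:JK} $J^\alpha_\mu(a)<\infty$ if and only if $\kav^\alpha_\mu(a)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L_j$ realize $\beta_\mu(a,2^{-j})$. Applying~\ref{lem:planes} to consecutive planes we obtain
\[
\dist(x,L_l)\le\dist(x,L_j)+C2^{-j}b(a,2^{1-j})\quad\text{for $l\ge j\ge0$ and $x\in\cball a{2^{-j}}$}\,.
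\]
Any limit $L_a$ of a subsequence of the $L_l$ satisfies~\ref{i:tangent}.

Assume $J^\alpha_\mu(a)<\infty$. Then~\ref{i:tangent} and~\eqref{eq:hardy} yield
\begin{equation}
\label{eq:tp}
\int_{\cball a1}\frac{\dist(y,L_a)^2}{|y-a|^{m+2+2\alpha}}\ud\mu(y)<\infty\,.
\end{equation}
Let $d=\diam(\{a,b_1,\ldots,b_{m+1}\})$. The wedge product of $m+1$ vectors parallel to $L_a$ vanishes, so $\HM^{m+1}(\simp(a,b_1,\ldots,b_{m+1}))\le Cd^m\sum_i\dist(b_i,L_a)$. The integrand of $\kav^\alpha_\mu(a)$ is thus at most $C\sum_i\dist(b_i,L_a)^2d^{-m(m+1)-2-2\alpha}$. Integrating the $i$-th term in the other $m$ variables, with the help of~\eqref{eq:growth}, gives at most a constant multiple of the integrand of~\eqref{eq:tp}. Hence $\kav^\alpha_\mu(a)<\infty$.

For the converse let $X_r$ be the set of $(b_1,\ldots,b_m)\in\cball ar^m$ with $|(b_1-a)\wedge\cdots\wedge(b_m-a)|\ge\tau^mr^m$. Choosing the points successively and using~\ref{rem:spread}, we find $\mu^m(X_r)\ge(cr^m/2)^m$ for a fixed small $\tau$ and all $r\le1$. On $X_r$ the volume of the simplex is at least $\tau^mr^m/(m+1)!$ times the distance of $b_{m+1}$ from the plane through $a,b_1,\ldots,b_m$. So the part of $\kav^\alpha_\mu(a)$ over $X_r\times\cball ar$ is at least $C^{-1}r^{-2\alpha}\beta_\mu(a,r)^2$. A tuple belongs to $X_r$ only if $\tau^mr\le|b_1-a|\le r$. Integration with respect to $\ud r/r$ therefore gives $J^\alpha_\mu(a)\le C\kav^\alpha_\mu(a)$.
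\end{proof}

\begin{lem}
\label{lem:graphs}
Suppose $F$ is compact, and $c,N\in(0,\infty)$, and $\mu(\cball ar)\ge cr^m$ and $b(a,r)\le Nr^\alpha$ for $a\in F$ and $0<r\le1$. Then near each of its points $F$ is contained in an isometric image of the graph of a compactly supported $f\in\cnt^{1,\alpha}(\R^m,\R^{n-m})$. If $J^\alpha_\mu$ is bounded on $F$, then one can take $f\in W^{1+\alpha,2}$.
\end{lem}

\begin{proof}
Let $a,a'\in F$ and $r=|a-a'|\le\frac18$. We apply~\ref{lem:planes} to $L_{a'}$ and $L_a$ in $\cball ar$, first with $x=a'$ and then with $x$ tending to infinity in $L_{a'}$. It follows that $\dist(a',L_a)/r$ and the angle between the two planes are at most $C(b(a,8r)+b(a',8r))\le Cr^\alpha$. Hence, in suitable coordinates, the intersection of $F$ with a small closed ball is the graph of a Lipschitz function $f$ over a compact set $Z\subseteq\R^m$, and the planes $L_a$ are graphs of affine maps with linear parts $A_x$, $x\in Z$. Writing $b(x,r)$ for $b((x,f(x)),r)$ we have, for distinct $x,y\in Z$,
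\begin{equation}
\label{eq:jets}
\frac{|f(y)-f(x)-A_x(y-x)|}{|x-y|}+\|A_x-A_y\|\le Cb(x,C|x-y|)+Cb(y,C|x-y|)\,.
\end{equation}
Let $d(x)=\dist(x,Z)$. Whitney's construction~\cite[VI.2.3]{Ste70} extends $f$ to a compactly supported function of class $\cnt^{1,\alpha}$ with $Df(x)=A_x$ on $Z$ and $\|D^2f\|\le Cd^{\alpha-1}$ off $Z$.

Assume $J^\alpha_\mu$ is bounded on $F$. We must show that $\|Df(x)-Df(y)\|^2|x-y|^{-m-2\alpha}$ is integrable. It suffices to consider $x$ in a bounded set, $|x-y|$ small, and $d(y)\le d(x)$. If $|x-y|\le4d(x)$, then $\|Df(x)-Df(y)\|\le Cd(x)^{\alpha-1}|x-y|$ and the integral over such $y$ is bounded. If $|x-y|>4d(x)$, let $x'$ and $y'$ be nearest points of $Z$ to $x$ and $y$, chosen in a Borel way. By~\eqref{eq:jets}
\[
\|Df(x)-Df(y)\|\le Cd(x)^\alpha+Cb(x',C|x-y|)+Cb(y',C|x-y|)\,.
\]
We integrate the contributions of the first two terms in $y$ and that of the third term in $x$. By~\eqref{eq:hardy} each result is bounded.
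\end{proof}

\begin{cor}
\label{cor:graphs}
The set of points $a$ with $\density^m_*(\mu,a)>0$ and $J^\alpha_\mu(a)<\infty$ is $\mu$ almost covered by countably many Sobolev graphs.
\end{cor}

\begin{proof}
By~\eqref{eq:hardy} and inner regularity, $\mu$ almost all of this Borel set is a countable union of compact sets to which~\ref{lem:graphs} applies.
\end{proof}

\section{Existence of densities}
\label{sec:density}

From now on $m$ is again a real number, unless stated otherwise.

\begin{prop}
\label{prop:density}
Suppose $\mu$ satisfies~\eqref{eq:growth} and~\eqref{eq:R}. Then
\[
u(x,r)=r^{-m}\int\exp\Bigl(-\frac{|x-y|^2}{2r^2}\Bigr)\ud\mu(y)
\]
has a limit as $r\downarrow0$ for $\mu$ almost all $x\in U$. At such points $\density^{*m}(\mu,x)>0$ implies $\density^m_*(\mu,x)>0$.
\end{prop}

\begin{proof}
By~\eqref{eq:growth} the functions $r\partial_ru$ and $r^iD_x^iu$, $0\le i\le3$, are bounded. Moreover, for each $\tau>0$ there is $\Lambda<\infty$ such that
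\begin{equation}
\label{eq:gauss}
u(x,r)\ge\tau\quad\text{implies}\quad\mu(\cball x{\Lambda r})\ge\tfrac12\tau r^m\,.
\end{equation}
Since also $u(x,r)\ge\frac12r^{-m}\mu(\cball xr)$, the last assertion follows.

Set $G=r\nabla_xu$ and $Q=r^2D^2_xu$. Differentiation shows that
\begin{equation}
\label{eq:hessian}
Q+u\,\mathrm{id}=r^{-m-2}\int(y-x)\otimes(y-x)\,e^{-|x-y|^2/(2r^2)}\ud\mu(y)\ge0\,,\quad r\partial_ru=\trace(Q+u\,\mathrm{id})-mu\,.
\end{equation}
With $\Phi(t)=t^{s+1}e^{-t^2/(2r^2)}$ we have $G=-r^{-m-1}\int_0^\infty\Phi'(\varepsilon)R_\varepsilon\mu\ud\varepsilon$ and $\int_0^\infty|\Phi'|=Cr^{s+1}$. Fix a compact set $S\subseteq U$ and $\tau>0$; constants may depend on both. By~\eqref{eq:R} and Minkowski's inequality
\begin{equation}
\label{eq:G}
\int_S|G(x,r)|^2\ud\mu(x)\le Cr^{2\alpha}\,.
\end{equation}
Let $j$ be the least integer with $j\ge m$. For $0<r\le1$ put $\eta=r^{\alpha/2}$ and $\delta=r^\kappa$, where $\kappa\in(0,\alpha/2)$ is chosen below. Let $\Sigma_r$ be the set of $x\in S$ such that $u(x,r)\ge\tau$ and $Q(x,r)$ has at least $n-j+1$ eigenvalues of modulus greater than $\delta$. We claim that
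\begin{equation}
\label{eq:Sigma}
\mu(\Sigma_r)\le Cr^\kappa\,.
\end{equation}

By~\eqref{eq:G} the part of $\Sigma_r$ where $|G|>\eta$ has measure at most $Cr^\alpha$. Let $\Sigma'$ be the remaining part. Take $x\in\Sigma'$ and let $T$ be spanned by $n-j+1$ orthonormal eigenvectors of $Q(x,r)$ with eigenvalues of modulus greater than $\delta$. Put $\rho=c\delta r$ with $c$ small. For $y,z\in\Sigma'\cap\cball x\rho$ the bound on $D^3_xu$ gives
\[
\delta|\proj T(y-z)|\le|Q(x,r)(y-z)|\le r|G(y,r)-G(z,r)|+\tfrac12\delta|y-z|\,,
\]
whence $|\proj T(y-z)|\le4\lambda r+|\pproj T(y-z)|$ with $\lambda=\eta/\delta\le1$. As $\dim T^\perp=j-1$, the set $\Sigma'\cap\cball x\rho$ can be covered by $C\lambda^{1-j}$ balls of radius $C\lambda r$. Its measure is thus at most $C\lambda^{m-j+1}r^m$. By~\eqref{eq:gauss} an $r$-separated subset of $\Sigma'$ has at most $Cr^{-m}$ points, so $C\delta^{-n}r^{-m}$ balls $\cball x\rho$ with $x\in\Sigma'$ cover $\Sigma'$. Therefore $\mu(\Sigma')\le C\delta^{-n}\lambda^{m-j+1}$. Since $m-j+1>0$, this proves~\eqref{eq:Sigma} for small $\kappa$.

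If $x\in S\without\Sigma_r$ and $u(x,r)\ge\tau$, then $Q+u\,\mathrm{id}$ has at least $j$ eigenvalues not smaller than $u-\delta$ and the others are nonnegative. So $r\partial_ru\ge-n\delta$ by~\eqref{eq:hessian}. Consequently, for $x\in S$ and almost all $r\le1$,
\[
r\partial_r\max\{u(x,r),\tau\}\ge-nr^\kappa-C\mathbf 1_{\Sigma_r}(x)\,.
\]
By~\eqref{eq:Sigma} the right side is integrable over $(0,1)$ with respect to $\ud r/r$ for $\mu$ almost all $x\in S$. For these $x$ the bounded function $\max\{u(x,r),\tau\}$ has a limit as $r\downarrow0$. It remains to let $\tau$ tend to zero along a sequence and to exhaust $U$.
\end{proof}

\section{Stationary measures}
\label{sec:stationary}

\begin{lem}
\label{lem:max}
Suppose $\nu$ is stationary, and $0\in\spt\nu$, and $h:\R^n\to\R$ is linear and nonnegative on $\spt\nu$. Then $h=0$ on $\spt\nu$.
\end{lem}

\begin{proof}
Fix a smooth $\psi\ge0$ with support in $\oball01$ and $\psi(0)=1$. For any compactly supported Lipschitz $\varphi\ge0$, stationarity and~\eqref{eq:annuli} give
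\begin{align*}
\en_\nu(\psi,\varphi)&=\en_\nu(\psi,\varphi)-\sum_{i=1}^n\en_\nu(x_i,\varphi\,\partial_i\psi)\\
&=\iint\varphi(x)\bigl(\psi(x)-\psi(y)-\nabla\psi(x)\bullet(x-y)\bigr)k(x,y)\ud\nu(y)\ud\nu(x)\le C\int\varphi\ud\nu\,.
\end{align*}
Let $\delta>0$ and $v=\delta\psi-h$. On $\spt\nu$ the positive part $v^+$ vanishes outside $\cball01$, so it agrees there with a function $\varphi$ as above. Also $\int\varphi\ud\nu>0$, because $v(0)>0$. We have $(v(x)-v(y))(v^+(x)-v^+(y))\ge v^+(x)v^-(y)+v^+(y)v^-(x)$ and $\en_\nu(h,\varphi)=0$. Hence
\[
\int\varphi\ud\nu\int\frac{v^-(y)}{(1+|y|)^{s+1}}\ud\nu(y)\le\en_\nu(v,\varphi)=\delta\en_\nu(\psi,\varphi)\le C\delta\int\varphi\ud\nu\,.
\]
Divide by $\int\varphi\ud\nu$ and let $\delta\downarrow0$.
\end{proof}

\begin{cor}
\label{cor:flat}
Suppose $\mu$ satisfies~\eqref{eq:growth} and~\eqref{eq:V}. For $\mu$ almost all $a\in U$ with $\density^m_*(\mu,a)>0$ we have
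\begin{equation}
\label{eq:lebesgue}
\limsup_{r\downarrow0}r^{-m}\int_{\cball ar}|H|\ud\mu<\infty\,,
\end{equation}
and there are $r_l\downarrow0$ such that $\mu_{a,r_l}$ converges weakly to a measure whose support is a linear subspace of dimension $m$.
\end{cor}

\begin{proof}
Inequality~\eqref{eq:lebesgue} holds at Lebesgue points of $H$. By~\cite[14.4, 14.7, 14.16]{Mat95}, for almost all $a$ in question the set $\Tan(\mu,a)$ of tangent measures is nonempty and each $\nu\in\Tan(\mu,a)$ has the following properties. It is a constant multiple of a limit of measures $\mu_{a,r_l}$ with $r_l\downarrow0$, and $0\in\spt\nu$. The ratio $r^{-m}\nu(\cball xr)$ is bounded away from $0$ and $\infty$ for $x\in\spt\nu$ and $r>0$. Finally, $\Tan(\nu,x)\subseteq\Tan(\mu,a)$ for $x\in\spt\nu$. By~\eqref{eq:limit} and~\eqref{eq:lebesgue} each such $\nu$ is stationary, since $\alpha>0$.

Choose $\nu\in\Tan(\mu,a)$ for which the linear span $T$ of $\spt\nu$ has the least dimension. Suppose there is $x\in T\without\spt\nu$ and let $z$ be a point of $\spt\nu$ nearest to $x$. A tangent measure of $\nu$ at $z$ is supported in $\{y\in T:y\bullet(z-x)\ge0\}$. By~\ref{lem:max} it is supported in a proper subspace of $T$, which contradicts the choice of $\nu$. Thus $\spt\nu=T$, and the density bounds force $\dim T=m$.
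\end{proof}

The next result is needed because the density of a flat limit is a priori only bounded. Formally the equation says that the density times its own Riesz transform vanishes. The second factor is only a distribution, so one cannot divide by the first.

\begin{prop}
\label{prop:liouville}
Suppose $m$ is an integer and $\nu$ is stationary and supported in an $m$ dimensional plane $P$. Then $\nu$ is a constant multiple of $\HM^m\restrict P$.
\end{prop}

\begin{proof}
Identify $P$ with $\R^m$ and assume $\nu\ne0$. By~\eqref{eq:growth}, after multiplying $\nu$ by a constant, $\nu=(1-w)\LM^m$ where $0\le w\le1$ and $\operatorname{ess\,inf}w=0$. We shall show that $w$ is constant.

\emph{Step 1: the equation.} Set $\eta=\min\{\alpha,1-\alpha\}$ and $N(z)=\min\{|z|^{1-s},|z|^{-s}\}$. For $\rho\ge1$ the integral of $N$ over $\{|z|<1/\rho\}\cup\{|z|>\rho\}$ is at most $C\rho^{-\eta}$. We say that a $\cnt^1$ vector field $X$ on $\R^m$ has \emph{decay} $\lambda$ if $|X(x)|+\|DX(x)\|\le C(1+|x|)^{-\lambda}$. In that case
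\begin{equation}
\label{eq:majorant}
|X(x)-X(y)|\,|K(x-y)|\le C\bigl((1+|x|)^{-\lambda}+(1+|y|)^{-\lambda}\bigr)N(x-y)\,.
\end{equation}
For $X$ with decay $m+\eta$ and bounded $f$, $g$ define
\begin{gather*}
B_X(f,g)=\frac12\iint(X(x)-X(y))\bullet K(x-y)f(x)g(y)\ud x\ud y\,,\\
\mathcal AX(x)=\int(X(x)-X(y))\bullet K(x-y)\ud y\,.
\end{gather*}
The form $B_X$ is symmetric. Stationarity and dominated convergence give $B_X(1-w,1-w)=0$. The function $\mathcal AX$ is integrable and its Fourier transform is $ic_0|\xi|^{\alpha-1}\xi\bullet\widehat X(\xi)$ with $c_0>0$. In particular $B_X(1,1)=0$. Writing $1-w=(1-b)-(w-b)$ we obtain
\begin{equation}
\label{eq:quadratic}
(1-b)\int w\,\mathcal AX\ud x=B_X(w-b,w-b)\quad\text{for $b\in\R$}\,.
\end{equation}

Let $p$ and $q$ have Fourier transforms $e^{-|\xi|^{1+\alpha}}$ and $|\xi|^{1-\alpha}e^{-|\xi|^{1+\alpha}}$. The stable density $p$ is comparable to $(1+|x|)^{-s-1}$; see~\cite{BG60}. The usual estimates for symbols with a power singularity at the origin show that $X_0=(1+\alpha)c_0^{-1}\nabla p$ has decay $s+2$ and that $X_i=-c_0^{-1}q\,e_i$, $1\le i\le m$, has decay $m+1-\alpha$. Set
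\[
W(x,r)=\int w(x+ry)p(y)\ud y\,,\qquad\Omega(x,r)=r|\nabla_{x,r}W(x,r)|\,.
\]
Comparing Fourier transforms we find
\begin{equation}
\label{eq:derivatives}
\partial_rW(0,1)=\int w\,\mathcal AX_0\ud x\,,\qquad\partial_iW(0,1)=\int w\,\mathcal AX_i\ud x\,.
\end{equation}
The hypotheses are invariant under translations and dilations, so the estimates proved below at $(0,1)$ hold at every $(x,r)$.

\emph{Step 2: $\Omega\le CW^{1+\kappa}$ for some $\kappa>0$.} Suppose $m<\lambda\le s+1$, and $X$ has decay $\lambda+\eta/2\ge m+\eta$, and $V=\int w(x)(1+|x|)^{-\lambda}\ud x$. The convolution $N*w$ is bounded, and $N*w\le C(\rho^{-\eta}+\rho^{2s}V)$ on $\cball0\rho$ for $\rho\ge1$. By~\eqref{eq:majorant} we get $|B_X(w,w)|\le CV(\rho^{-\eta/2}+\rho^{2s}V)$. The choice $\rho=1+V^{-1/(2s+\eta)}$ gives
\begin{equation}
\label{eq:superlinear}
|B_X(w,w)|\le CV^{1+\kappa}\,,\quad\text{where }\kappa=\eta/(4s+2\eta)\,.
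\end{equation}
Use this with $X=X_0$ and $\lambda=s+1$. By~\eqref{eq:derivatives} and~\eqref{eq:quadratic} with $b=0$ we obtain $|r\partial_rW|\le CW^{1+\kappa}$. Put $b=W(0,1)$; we may assume $b>0$. It follows that $W(0,r)\le2b$, and so $\int_{\cball0r}w\le Cbr^m$, for $1\le r\le\exp(C^{-1}b^{-\kappa})$. Hence $V\le Cb$ also for $\lambda=m+\eta/2$. Now~\eqref{eq:superlinear} with $X=X_i$ gives $|\partial_iW(0,1)|\le Cb^{1+\kappa}$.

\emph{Step 3: a quadratic estimate.} Suppose $L\ge1$, and $b=W(0,1)\le\frac12$, and $\Omega\le G$ on $D_L=\cball0{e^L}\times[e^{-L},e^L]$. We claim that
\begin{equation}
\label{eq:improve}
\Omega(0,1)\le C(L^2G^2+e^{-\eta L})\,.
\end{equation}
Every point of $D_L$ can be joined to $(0,1)$ inside $D_L$ by a path of length at most $4L$ in the metric $|\mathrm d(x,r)|/r$. Thus $\tilde w=W(\cdot,e^{-L})$ satisfies $|\tilde w-b|\le4LG$ on $\cball0{e^L}$. If $X$ is one of $X_0,\ldots,X_m$, then~\eqref{eq:majorant} gives
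\[
|B_X(\tilde w-b,\tilde w-b)|\le C(L^2G^2+e^{-\eta L})\,.
\]
Furthermore, with $g=w+\tilde w-2b$ and $\Psi(x)=\frac12\int(X(x)-X(y))\bullet K(x-y)g(y)\ud y$,
\begin{equation}
\label{eq:mollify}
B_X(w-b,w-b)-B_X(\tilde w-b,\tilde w-b)=\int(w-\tilde w)\Psi\ud x\,.
\end{equation}
Split $K$ by a smooth cutoff at distance $t$ from the origin. The inner part contributes to $\Psi$ a function of $L^1$ norm at most $Ct^{1-\alpha}$. The outer part contributes a function whose gradient has $L^1$ norm at most $Ct^{-\alpha}$. Taking $t=|z|$ we get $\|\Psi(\cdot+z)-\Psi\|_{L^1}\le C|z|^{1-\alpha}$. Moving the mollification from $w$ to $\Psi$, we bound~\eqref{eq:mollify} by $C\int|e^{-L}y|^{1-\alpha}p(y)\ud y\le Ce^{-\eta L}$. Now~\eqref{eq:improve} follows from~\eqref{eq:quadratic} and~\eqref{eq:derivatives}.

\emph{Step 4: iteration.} Call a pair $(\tau,G)$ \emph{good} if $\Omega\le G$ wherever $W\le\tau$. Let $(\tau,G)$ be good, with $\tau\le\frac12$ and $G>0$ small, and put $L=2\eta^{-1}\log(1/G)$. If $W(0,1)\le\tau-5LG$, then $W$ cannot reach $\tau$ along the paths used in Step~3. So $\Omega\le G$ on $D_L$ and~\eqref{eq:improve} gives $\Omega(0,1)\le G/2$. Hence $(\tau-5LG,G/2)$ is good.

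By Step~2 we can start from $(\tau_0,G_0)$ with $G_0=C\tau_0^{1+\kappa}$. Iterating, we decrease the first entry by at most $CG_0\log(1/G_0)$ in total, which is less than $\tau_0/2$ if $\tau_0$ is small. Therefore $\Omega=0$ on the open set $\{W<\tau_0/2\}$. This set is nonempty because $\operatorname{ess\,inf}w=0$. So some level set of $W$ is nonempty, open, and closed, and both $W$ and $w$ are constant.
\end{proof}

\section{Oscillation of the Riesz transform}
\label{sec:osc}

\begin{defin}
\label{def:g}
Suppose $\mu$ satisfies~\eqref{eq:growth}, and $H\in L^2_{\mathrm{loc}}(U,\mu;\R^n)$, and $\cball ar\subseteq U$. We define $g_\mu(a,r)$ as the supremum of $r^{-m/2}|\int\varphi H\ud\mu|$ over all Lipschitz functions $\varphi$ such that
\[
\spt\varphi\subseteq\cball ar\,,\qquad\int\varphi\ud\mu=0\,,\qquad\int\varphi^2\ud\mu+r^{1+\alpha}\en_\mu(\varphi)\le1\,.
\]
\end{defin}

Under the rescaling of section~\ref{sec:notation} we have $g_{\mu_{a,r}}(0,t)=r^\alpha g_\mu(a,rt)$. If $H$ is bounded, then so is $g_\mu$.

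\begin{lem}
\label{lem:osc}
For $\mu$ almost all $a\in U$ with $\density^m_*(\mu,a)>0$ the series $\sum_jg_\mu(a,2^{-j})^2$, taken over all sufficiently large $j$, converges.
\end{lem}

\begin{proof}
It suffices to consider a set $F$ whose $r_0$-neighborhood is relatively compact in $U$ and such that $\mu(\cball ar)\ge cr^m$ for $a\in F$ and $r\le r_0$. We may then assume $H\in L^2(\mu)$, and we treat each component of $H$ separately. For $2^{1-j}<r_0$ choose a maximal $2^{-j}$-separated subset $Z_j$ of $F$. For fixed $j$ the balls $B_{j,z}=\cball z{2^{1-j}}$, $z\in Z_j$, have bounded overlap. Let $\varphi_{j,z}$ be any function admissible in~\ref{def:g} for $B_{j,z}$.

Given finitely many nonzero numbers $t_{j,z}$ set $\Phi_j=\sum_zt_{j,z}\varphi_{j,z}$ and $t_j=(\sum_zt_{j,z}^2)^{1/2}$. Bounded overlap gives
\[
\int\Phi_j^2\ud\mu+2^{-j(1+\alpha)}\en_\mu(\Phi_j)\le Ct_j^2\,.
\]
Let $i<j$ and let $\lambda_z$ be the mean value of $\Phi_i$ on $B_{j,z}$. Since $\mu(B_{j,z})\ge c2^{-jm}$,
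\begin{align*}
\sum_{z\in Z_j}\int_{B_{j,z}}(\Phi_i-\lambda_z)^2\ud\mu&=\sum_{z\in Z_j}\frac1{2\mu(B_{j,z})}\iint_{B_{j,z}^2}(\Phi_i(x)-\Phi_i(y))^2\ud\mu(x)\ud\mu(y)\\
&\le C2^{-j(1+\alpha)}\en_\mu(\Phi_i)\,.
\end{align*}
Each $\varphi_{j,z}$ has integral zero, so $|\int\Phi_i\Phi_j\ud\mu|\le C2^{-(j-i)(1+\alpha)/2}t_it_j$. Consequently $\int(\sum_j\Phi_j)^2\ud\mu\le C\sum_{j,z}t_{j,z}^2$, and by duality $\sum_{j,z}(\int\varphi_{j,z}H\ud\mu)^2\le C\int H^2\ud\mu$. As the $\varphi_{j,z}$ were arbitrary,
\[
\sum_j\sum_{z\in Z_j}2^{-jm}g_\mu(z,2^{1-j})^2<\infty\,.
\]
By~\eqref{eq:growth} the function $\sum_{j,z}g_\mu(z,2^{1-j})^2\mathbf 1_{B_{j,z}}$ is $\mu$ integrable. It dominates a multiple of the series on $F$, because $g_\mu(a,2^{-j})\le Cg_\mu(z,2^{1-j})$ whenever $|a-z|\le2^{-j}$.
\end{proof}

\section{Proof of higher order rectifiability}
\label{sec:main}

In~\ref{lem:decay} and~\ref{cor:decay} we assume that $m$ is an integer, that $\mu$ satisfies~\eqref{eq:growth} and~\eqref{eq:V} with $\cball01\subseteq U$, and that
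\begin{equation}
\label{eq:center}
\mu(\cball0r)\ge M^{-1}r^m\quad\text{and}\quad\int_{\cball0r}|H|\ud\mu\le Mr^m\quad\text{for $0<r\le1$}\,.
\end{equation}
The lower bound is required only at the origin. Fix $\gamma=(1+\alpha)/2\in(\alpha,1)$ and set, for integers $i\ge0$,
\begin{gather*}
\beta_i=\beta_\mu(0,2^{-i})\,,\qquad E_i=2^{-\gamma i}\max\Bigl\{1,\max_{0\le j\le i}2^{\gamma j}\beta_j\Bigr\}\,,\\
F_i=2^{-\gamma i}\max_{0\le j\le i}2^{(\gamma-\alpha)j}g_\mu(0,2^{-j})\,.
\end{gather*}

\begin{lem}
\label{lem:decay}
There exists $\varepsilon=\varepsilon(n,m,\alpha,M)\in(0,1)$ such that $\beta_i=E_i\le\varepsilon$ implies $\varepsilon\beta_i\le F_i$.
\end{lem}

\begin{proof}
Suppose the assertion fails for $\varepsilon=1/l$, with a measure $\mu_l$ and an index $i_l$, for each $l\ge2$. Let $\sigma_l$ be the rescaling of $\mu_l$ at the origin with radius $2^{-i_l}$ and let $H_l$ be the corresponding function. Write $\en_l=\en_{\sigma_l}$, and $e_l=\beta_{\sigma_l}(0,1)$, and $B_R=\cball0R$. Then $2^{-\gamma i_l}\le e_l\to0$, so $i_l\to\infty$, and
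\begin{equation}
\label{eq:rescaled}
\beta_{\sigma_l}(0,2^N)\le2^{\gamma N}e_l\,,\qquad g_{\sigma_l}(0,2^N)\le2^{\gamma N}e_l/l\qquad\text{for $0\le N\le i_l$}\,.
\end{equation}
We pass to subsequences without relabeling.

\emph{Step 1: the limit measure.} Let $L_{l,N}$ realize $\beta_{\sigma_l}(0,2^N)$. By~\ref{lem:planes} and~\eqref{eq:rescaled} we have $\dist(x,L_{l,0})\le\dist(x,L_{l,N})+C2^{(1+\gamma)N}e_l$ for $|x|\le2^N$ and $N\le i_l$. Hence
\begin{equation}
\label{eq:height}
\int_{B_R}\dist(x,L_{l,0})^2\ud\sigma_l(x)\le Ce_l^2R^{m+2+2\gamma}\quad\text{for $R\ge1$}\,;
\end{equation}
for $R\ge2^{i_l}$ this is trivial, since then $e_lR^\gamma\ge1$. After rotations, all $L_{l,0}$ are parallel to $P=\R^m\times\{0\}$ and $\sigma_l$ converges weakly to some $\nu$. By~\eqref{eq:center} and~\eqref{eq:limit}, $\nu$ is stationary and $0\in\spt\nu$. By~\eqref{eq:height}, $\spt\nu\subseteq P$. So~\ref{prop:liouville} gives $\nu=\theta\,\HM^m\restrict P$ with a constant $\theta>0$.

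Call a sequence of affine functions $u_l:\R^n\to\R$ \emph{tame} if for some $C$
\[
|\nabla u_l|\le C/e_l\qquad\text{and}\qquad\int_{B_R}u_l^2\ud\sigma_l\le CR^{m+2+2\gamma}\quad\text{for $R\ge1$}\,.
\]
For such a sequence and $\rho\ge1$,
\begin{equation}
\label{eq:tail}
\int_{\R^n\without B_\rho}|u_l(y)|\,|y|^{-s-2}\ud\sigma_l(y)\le C\rho^{\gamma-\alpha-1}\,.
\end{equation}
Moreover, if $\varphi$ is Lipschitz, $\spt\varphi\subseteq B_R$, and $\int\varphi\ud\sigma_l=0$, then~\eqref{eq:linear} and~\eqref{eq:rescaled} give, for large $l$,
\begin{equation}
\label{eq:harmonic}
|\en_l(u_l,\varphi)|\le\frac{C_R}l\Bigl(\int\varphi^2\ud\sigma_l+\en_l(\varphi)\Bigr)^{1/2}\,.
\end{equation}

\emph{Step 2: the energy estimate.} We claim that for each tame sequence
\begin{equation}
\label{eq:energy}
\limsup_{l\to\infty}\iint_{B_R^2}(u_l(x)-u_l(y))^2k(x,y)\ud\sigma_l(x)\ud\sigma_l(y)<\infty\quad\text{for $R\ge1$}\,,
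\end{equation}
and that
\begin{equation}
\label{eq:strong}
\text{if $u_l\sigma_l\to0$ weakly, then}\quad\int_{B_1}u_l^2\ud\sigma_l\to0\,.
\end{equation}
Let $R\ge2$ and let $\chi$ be smooth with $\mathbf 1_{B_{R/2}}\le\chi\le\mathbf 1_{B_R}$. Choose $\lambda_l\in\R$ so that $v_l=u_l-\lambda_l$ satisfies $\int\chi^2v_l\ud\sigma_l=0$. The $\lambda_l$ are bounded, so $v_l$ is tame. Expanding the products one checks that
\[
\en_l(\chi v_l)=\en_l(u_l,\chi^2v_l)+\tfrac12I_l\,,\quad I_l=\iint v_l(x)v_l(y)(\chi(x)-\chi(y))^2k(x,y)\ud\sigma_l(x)\ud\sigma_l(y)\,.
\]
By~\eqref{eq:annuli} we have $\en_l(\chi^2v_l)\le C_R(1+\en_l(\chi v_l))$. Thus~\eqref{eq:harmonic} yields
\begin{equation}
\label{eq:caccioppoli}
\en_l(\chi v_l)\le C_Rl^{-1}(1+\en_l(\chi v_l))^{1/2}+|I_l|\,.
\end{equation}
Because $\int\chi^2v_l\ud\sigma_l=0$, we may replace the kernel $(\chi(x)-\chi(y))^2k(x,y)$ in $I_l$ by
\[
Z(x,y)=(\chi(x)-\chi(y))^2k(x,y)-\frac{\chi(x)^2}{(1+|y|)^{s+1}}-\frac{\chi(y)^2}{(1+|x|)^{s+1}}\,.
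\]
This kernel is symmetric, is continuous off the diagonal, and vanishes unless $x$ or $y$ lies in $B_R$. It is bounded by $C_R|x-y|^{1-s}$ on $B_{2R}^2$ and by $C_R|y|^{-s-2}$ for $|y|\ge2R$. By~\eqref{eq:annuli} and $2|v_l(x)v_l(y)|\le v_l(x)^2+v_l(y)^2$, the region $|x-y|\le t\le1$ contributes at most $C_Rt^{1-\alpha}$ to $I_l$. By~\eqref{eq:tail}, the region $\max\{|x|,|y|\}\ge\rho\ge2R$ contributes at most $C_R\rho^{\gamma-\alpha-1}$. So $I_l$ is bounded, and~\eqref{eq:caccioppoli} gives~\eqref{eq:energy}.

Suppose now that $u_l\sigma_l\to0$ weakly. Then $\lambda_l\to0$, and the products $(v_l\sigma_l)\times(v_l\sigma_l)$ have locally bounded variation and tend weakly to zero. Together with the two bounds just obtained this gives $I_l\to0$. Hence $\en_l(\chi v_l)\to0$ by~\eqref{eq:caccioppoli}. Finally
\[
\en_l(\chi v_l)\ge(3R)^{-s-1}\sigma_l(B_{2R}\without B_R)\int_{B_1}v_l^2\ud\sigma_l\,,
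\]
and $\sigma_l(B_{2R}\without B_R)$ has a positive limit. This proves~\eqref{eq:strong}.

\emph{Step 3: weak limits are affine.} Let $u_l$ be tame. Along a subsequence $u_l\sigma_l\to u\nu$ weakly, where $\int_{B_R}u^2\ud\nu\le CR^{m+2+2\gamma}$ for $R\ge1$. Let $\varphi$ be smooth with support in $B_R$, $R\ge2$, and $\int\varphi\ud\nu=0$. With $\chi$ as above choose $t_l\to0$ so that $\varphi_l=\varphi-t_l\chi$ has $\sigma_l$ integral zero. Then $\en_l(u_l,\varphi_l)\to0$ by~\eqref{eq:harmonic}.

For $0<t\le1$ put $k_t=\min\{k,t^{-s-1}\}$. By~\eqref{eq:energy},~\eqref{eq:annuli}, and the Schwarz inequality, replacing $k$ with $k_t$ changes $\en_l(u_l,\varphi_l)$ by at most $Ct^{(1-\alpha)/2}$. The modified expression equals $\int u_l\Lambda_{l,t}\ud\sigma_l$, where
\[
\Lambda_{l,t}(x)=\int(\varphi_l(x)-\varphi_l(y))k_t(x,y)\ud\sigma_l(y)\,.
\]
As $l\to\infty$ these functions converge locally uniformly to the function $\Lambda_t$ formed in the same way from $\varphi$ and $\nu$. Since $\varphi_l$ has integral zero, $|\Lambda_{l,t}(x)|\le C|x|^{-s-2}$ for $|x|\ge2R$, uniformly in $l$ and $t$. Using~\eqref{eq:tail} we conclude that $|\int u\Lambda_t\ud\nu|\le Ct^{(1-\alpha)/2}$. Because $\theta$ is constant, $\Lambda_t$ converges boundedly on $P$, as $t\downarrow0$, to a positive multiple of $(-\Delta)^{(1+\alpha)/2}(\varphi|_P)$. Therefore
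\[
\int_Pu\,(-\Delta)^{(1+\alpha)/2}\varphi\ud\HM^m=0
\]
for all smooth compactly supported $\varphi$ on $P$ with integral zero. This extends to Schwartz functions with integral zero, since for them $(1+|x|)^{s+2}|(-\Delta)^{(1+\alpha)/2}\varphi(x)|$ is bounded by a Schwartz seminorm of $\varphi$. Every Schwartz function whose Fourier transform has compact support away from the origin is of the form $(-\Delta)^{(1+\alpha)/2}\varphi$ with such a $\varphi$. So the Fourier transform of $u$ is supported at the origin and $u$ is a polynomial. It is affine because $\gamma<1$.

\emph{Step 4: the contradiction.} The plane $L_{l,0}$ is given by equations $x_q=c_{l,q}$ for $m<q\le n$. By~\eqref{eq:height} each sequence $u^q_l(x)=(x_q-c_{l,q})/e_l$ is tame. Let $u^q$ be its affine limit from Step~3. Then $\tilde u^q_l=u^q_l-u^q\circ\proj P$ is tame and $\tilde u^q_l\sigma_l\to0$ weakly. The common zero set $L'_l$ of the functions $\tilde u_l^q$, $m<q\le n$, is an $m$ dimensional plane, and $\dist(x,L'_l)^2\le e_l^2\sum_q\tilde u^q_l(x)^2$. By the definition of $e_l$,
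\[
1\le e_l^{-2}\int_{B_1}\dist(x,L'_l)^2\ud\sigma_l(x)\le\sum_q\int_{B_1}(\tilde u_l^q)^2\ud\sigma_l\,.
\]
The right side tends to zero by~\eqref{eq:strong}, which is a contradiction.
\end{proof}

\begin{cor}
\label{cor:decay}
There exists $\varepsilon_0=\varepsilon_0(n,m,\alpha,M)>0$ such that if $E_{i_0}\le\varepsilon_0$ and $F_i\le\varepsilon_0^2$ for all $i>i_0$, then
\[
\beta_i\le2^{-\gamma(i-i_0)}+F_i/\varepsilon_0\quad\text{for $i\ge i_0$}\,.
\]
\end{cor}

\begin{proof}
Take $\varepsilon$ from~\ref{lem:decay} and $\varepsilon_0=2^{-(m+2)/2}\varepsilon$. We have $E_i=\max\{\beta_i,2^{-\gamma}E_{i-1}\}$. If $i>i_0$ and $E_{i-1}\le\varepsilon_0$, then $\beta_i\le\varepsilon$ and~\ref{lem:decay} gives $E_i\le\max\{2^{-\gamma}E_{i-1},F_i/\varepsilon_0\}\le\varepsilon_0$. The assertion follows by induction, since $2^{\gamma i}F_i$ is nondecreasing.
\end{proof}

We can now prove the first part of the main theorem.

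\begin{proof}[Proof of~\ref{thm:main}, except for the last sentence]
Since~\eqref{eq:R} implies~\eqref{eq:V}, case~\ref{i:upper} reduces to case~\ref{i:lower} by~\ref{prop:density}. In case~\ref{i:lower}, $m$ is an integer by~\ref{cor:flat}. Let $a\in A$ satisfy the conclusions of~\ref{cor:flat} and~\ref{lem:osc}. After a translation, a dyadic dilation, and an increase of $M$, we may assume that $a=0$, and $\cball01\subseteq U$, and~\eqref{eq:center} holds. As $\gamma>\alpha$,
\[
\sum_{i\ge0}(2^{\alpha i}F_i)^2\le\sum_{i\ge0}\sum_{j=0}^i2^{-2(\gamma-\alpha)(i-j)}g_\mu(0,2^{-j})^2<\infty\,.
\]
In particular $F_i\to0$. Let $r_l$ be as in~\ref{cor:flat} and choose $i_l$ with $r_l/2<2^{-i_l}\le r_l$. Then $\beta_{i_l-N}\to0$ for each fixed $N$. Since the $\beta_i$ are bounded, $E_{i_l}\to0$. Hence~\ref{cor:decay} applies for some $i_0$ and gives $\sum_i(2^{\alpha i}\beta_i)^2<\infty$, that is, $J^\alpha_\mu(a)<\infty$. The remaining assertions follow from~\ref{lem:curvature}\ref{i:JK} and~\ref{cor:graphs}.
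\end{proof}

\begin{proof}[Proof of~\ref{thm:reg}]
Let $a$ satisfy the conclusion of~\ref{cor:flat}; in particular $m$ is an integer. After a dilation and an increase of $M$, we have $\cball a2\subseteq U$ and~\eqref{eq:center} holds with any $a'\in\cball a1\cap\spt\mu$ in place of the origin. Denote the corresponding quantities by $E_i(a')$ and $F_i(a')$. As $H$ is bounded, $F_i(a')\le C2^{-\alpha i}$. Also $E_i(a')\le CE_i(a)$ whenever $|a'-a|\le2^{-i}$, and $\liminf_iE_i(a)=0$ as in the previous proof. So there is $i_0$ such that~\ref{cor:decay} applies at all points $a'$ of $F=\cball a{2^{-i_0}}\cap\spt\mu$. It gives $\beta_\mu(a',r)\le Cr^\alpha$ for $a'\in F$ and $r\le1$.

By~\ref{lem:graphs}, near $a$ the set $\spt\mu$ is the part of a $\cnt^{1,\alpha}$ graph lying over a compact set $Z\subseteq\R^m$. Suppose the projection $x_0$ of $a$ is not an interior point of $Z$. Take $x\notin Z$ close to $x_0$ and a point $z\in Z$ nearest to $x$. A blow-up of $\mu$ at the point of the graph over $z$ is a nonzero stationary measure supported in a half of the tangent plane. This contradicts~\ref{prop:liouville}.
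\end{proof}

\section{The converse and sharpness of the exponent $\alpha$}
\label{sec:converse}

Here $m$ is an integer.

\begin{lem}
\label{lem:converse}
Suppose $f\in\cnt^{1,\alpha}\cap W^{1+\alpha,2}(\R^m,\R^{n-m})$ has compact support and $\nu$ is the image of $\LM^m$ under $x\mapsto(x,f(x))$. Then $\nu$ satisfies~\eqref{eq:growth} and~\eqref{eq:R} with $U=\R^n$.
\end{lem}

\begin{proof}
The growth bound is clear, and by~\eqref{eq:annuli} it suffices to consider $\varepsilon<1$. For $x,z\in\R^m$ write $A=Df(x)$ and $f(x)-f(x-z)=Az+\rho$, so that $|\rho|\le C|z|^{1+\alpha}$. Then $R_\varepsilon\nu(x,f(x))$ is the integral of $K(z,Az+\rho)$ over the set of $z$ with $|(z,Az+\rho)|>\varepsilon$. The region $|z|>1$ gives a bounded contribution.

Next consider $D=\{z:|z|\le\varepsilon<|(z,Az+\rho)|\}$ and the symmetric set $D_0=\{z:|z|\le\varepsilon<|(z,Az)|\}$. On both sets $|z|$ is comparable to $\varepsilon$, so $|K(z,Az)|\le C\varepsilon^{-m-\alpha}$ and $|K(z,Az+\rho)-K(z,Az)|\le C\varepsilon^{-m}$. Their symmetric difference has measure at most $C\varepsilon^{m+\alpha}$, and $\int_{D_0}K(z,Az)\ud z=0$. Hence the contribution of $D$ is bounded.

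On $\{\varepsilon<|z|\le1\}$ we expand
\[
K(z,Az+\rho)=K(z,Az)+\Upsilon_A(z)\rho+O(|\rho|^2|z|^{-s-2})\,,
\]
where $\Upsilon_A(z)$ is the derivative of $K$ in the last $n-m$ variables at $(z,Az)$. The first term is odd in $z$, and the last one is $O(|z|^{\alpha-m})$ and thus integrable. The kernel $\Upsilon_A$ is even, so the middle term contributes $S_{Df(x)}(x)$, where for a fixed matrix $A$
\[
S_A(x)=\int_{\{\varepsilon<|z|\le1\}}\Upsilon_A(z)(f(x)-f(x-z))\ud z\,.
\]
For $A$ in a bounded set, $\Upsilon_A(z)$ and each of its derivatives in $A$ are even and bounded by $C|z|^{-m-1-\alpha}$. The corresponding Fourier multipliers are therefore bounded by
\[
C\int(1-\cos(\xi\bullet z))|z|^{-m-1-\alpha}\ud z=C|\xi|^{1+\alpha}\,,
\]
uniformly in $\varepsilon$. The Sobolev embedding in the variable $A$ and Plancherel's theorem bound the $L^2$ norm of $\sup_A|S_A|$ by $C\|f\|_{W^{1+\alpha,2}}$.
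\end{proof}

\begin{proof}[Proof of~\ref{thm:char}]
By~\ref{prop:density} and~\ref{thm:main} the measures in~\ref{i:riesz} satisfy~\eqref{eq:kol}, so~\ref{i:riesz} implies~\ref{i:menger}.

Suppose $\nu$ satisfies~\eqref{eq:kol}. Then $\nu$ is carried by countably many compact sets $F$ such that $\nu\restrict F$ satisfies~\eqref{eq:growth} for some $M$. In particular $\nu\ll\HM^m$. Each $\nu\restrict F$ again satisfies~\eqref{eq:kol}, by the density theorem and because $\kav^\alpha_{\nu\restrict F}\le\kav^\alpha_\nu$. By~\ref{lem:curvature}\ref{i:JK} and~\ref{cor:graphs} it is carried by countably many Sobolev graphs. Thus~\ref{i:menger} implies~\ref{i:graphs}.

The measure in~\ref{lem:converse} is comparable to $\HM^m$ restricted to the graph, and~\eqref{eq:R} is invariant under isometries. Hence~\ref{i:graphs} implies~\ref{i:riesz}.
\end{proof}

\begin{proof}[Proof of the last sentence of~\ref{thm:main}]
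Let $\alpha<\alpha''<\alpha'\le1$. By~\cite[Appendix]{AS94}, see also~\cite[\S8]{Kol17}, there is a compactly supported $f\in\cnt^{1,\alpha''}(\R^m,\R^{n-m})$ whose graph is not countably $(\HM^m,m)$ rectifiable of class $\cnt^{1,\alpha'}$. Such a function belongs to $W^{1+\alpha,2}$. The measure $\nu$ of~\ref{lem:converse} has positive lower density on the whole graph and satisfies~\eqref{eq:growth},~\eqref{eq:R}, and~\eqref{eq:V}.
\end{proof}

{\footnotesize
\begin{thebibliography}{JNRT20}

\bibitem[All72]{All72}
W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem[AS94]{AS94}
G.~Anzellotti and R.~Serapioni. $\mathcal C^k$-rectifiable sets. \emph{J. Reine Angew. Math.}, 453:1--20, 1994.

\bibitem[BG60]{BG60}
R.~M. Blumenthal and R.~K. Getoor. Some theorems on stable processes. \emph{Trans. Amer. Math. Soc.}, 95:263--273, 1960.

\bibitem[BK12]{BK12}
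S.~Blatt and S.~Kolasi\'nski. Sharp boundedness and regularizing effects of the integral Menger curvature for submanifolds. \emph{Adv. Math.}, 230:839--852, 2012.

\bibitem[CCV11]{CCV11}
L.~Caffarelli, C.~H. Chan, and A.~Vasseur. Regularity theory for parabolic nonlinear integral operators. \emph{J. Amer. Math. Soc.}, 24:849--869, 2011.

\bibitem[CRS10]{CRS10}
L.~Caffarelli, J.-M. Roquejoffre, and O.~Savin. Nonlocal minimal surfaces. \emph{Comm. Pure Appl. Math.}, 63:1111--1144, 2010.

\bibitem[DI22]{DI22}
G.~Del Nin and K.~O. Idu. Geometric criteria for $C^{1,\alpha}$ rectifiability. \emph{J. Lond. Math. Soc. (2)}, 105, 2022. arXiv:1909.10625.

\bibitem[DS93]{DS93}
G.~David and S.~Semmes. \emph{Analysis of and on uniformly rectifiable sets}. American Mathematical Society, 1993.

\bibitem[Far99]{Far99}
H.~M. Farag. The Riesz kernels do not give rise to higher-dimensional analogues of the Menger--Melnikov curvature. \emph{Publ. Mat.}, 43:251--260, 1999.

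\bibitem[Fed69]{Fed69}
H.~Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem[GG20]{GG20}
S.~Ghinassi and M.~Goering. Menger curvatures and $C^{1,\alpha}$ rectifiability of measures. \emph{Arch. Math.}, 114, 2020. arXiv:1908.11471.

\bibitem[Ghi20]{Ghi20}
S.~Ghinassi. Sufficient conditions for $C^{1,\alpha}$ parametrization and rectifiability. \emph{Ann. Acad. Sci. Fenn. Math.}, 45, 2020. arXiv:1709.06015.

\bibitem[JNRT20]{JNRT20}
B.~Jaye, F.~Nazarov, M.~C. Reguera, and X.~Tolsa. The Riesz transform of codimension smaller than one and the Wolff energy. \emph{Mem. Amer. Math. Soc.}, 266, 2020.

\bibitem[Kol17]{Kol17}
S.~Kolasi\'nski. Higher order rectifiability of measures via averaged discrete curvatures. \emph{Rev. Mat. Iberoam.}, 33, 2017. arXiv:1506.00507.

\bibitem[KP02]{KP02}
B.~Kirchheim and D.~Preiss. Uniformly distributed measures in Euclidean spaces. \emph{Math. Scand.}, 90:152--160, 2002.

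\bibitem[L\'eg99]{Leg99}
J.~C. L\'eger. Menger curvature and rectifiability. \emph{Ann. of Math. (2)}, 149:831--869, 1999.

\bibitem[LW09]{LW09}
G.~Lerman and J.~T. Whitehouse. High-dimensional Menger-type curvatures. Part II. \emph{Constr. Approx.}, 30:325--360, 2009.

\bibitem[LW11]{LW11}
G.~Lerman and J.~T. Whitehouse. High-dimensional Menger-type curvatures. Part I. \emph{Rev. Mat. Iberoam.}, 27:493--555, 2011.

\bibitem[Mat95]{Mat95}
P.~Mattila. \emph{Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem[Men13]{Men13}
U.~Menne. Second order rectifiability of integral varifolds of locally bounded first variation. \emph{J. Geom. Anal.}, 23:709--763, 2013.

\bibitem[Meu18]{Meu18}
M.~Meurer. Integral Menger curvature and rectifiability of $n$-dimensional Borel sets in Euclidean $N$-space. \emph{Trans. Amer. Math. Soc.}, 370, 2018. arXiv:1510.04523.

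\bibitem[MMV96]{MMV96}
P.~Mattila, M.~S. Melnikov, and J.~Verdera. The Cauchy integral, analytic capacity, and uniform rectifiability. \emph{Ann. of Math. (2)}, 144:127--136, 1996.

\bibitem[MMV16]{MMV16}
D.~Mitrea, M.~Mitrea, and J.~Verdera. Characterizing regularity of domains via the Riesz transforms on their boundaries. \emph{Anal. PDE}, 9:955--1018, 2016.

\bibitem[MP95]{MP95}
P.~Mattila and D.~Preiss. Rectifiable measures in $\R^n$ and existence of principal values for singular integrals. \emph{J. London Math. Soc. (2)}, 52:482--496, 1995.

\bibitem[NTV14]{NTV14}
F.~Nazarov, X.~Tolsa, and A.~Volberg. On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1. \emph{Acta Math.}, 213:237--321, 2014.

\bibitem[Ope26]{OAI26}
OpenAI. Riesz transforms and uniform rectifiability in higher codimension. Preprint, September 2026. \url{https://github.com/openai/math}.

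\bibitem[Ser15]{Ser15}
J.~Serra. Regularity for fully nonlinear nonlocal parabolic equations with rough kernels. \emph{Calc. Var. Partial Differential Equations}, 54:615--629, 2015.

\bibitem[Ste70]{Ste70}
E.~M. Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.

\bibitem[Tol08]{Tol08}
X.~Tolsa. Principal values for Riesz transforms and rectifiability. \emph{J. Funct. Anal.}, 254:1811--1863, 2008.

\bibitem[Vih96]{Vih96}
M.~Vihtil\"a. The boundedness of Riesz $s$-transforms of measures in $\R^n$. \emph{Proc. Amer. Math. Soc.}, 124:3797--3804, 1996.

\end{thebibliography}
}

\end{document}
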